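\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\KK}{\mathrm{K}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cQ}{\mathcal{Q}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\title{The Betti Table of a General Curve of Degree at Least $2g$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We compute every graded Betti number of a general curve of genus $g$ with a general line bundle of any degree $d\geq 2g$, and show that syzygies of minimal rank span its linear strand.
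\end{abstract}
\maketitle
\setcounter{section}{-1}

\section{Introduction}

This paper is about the number of syzygies of a curve whose degree is at least twice its genus.\smallskip

Let $C$ be a smooth complex projective curve of genus $g\geq2$, let $L$ be a line bundle of degree $d\geq 2g$, and set $r=d-g$. Apart from the entry $b_{0,0}=1$, the Betti table of the section ring of $L$ has two rows,
$$b_{p,q}:=\dim \KK_{p,q}(C,L),\qquad q=1,2.$$
Riemann--Roch gives the differences $b_{p,1}-b_{p-1,2}$. So the table is known along every diagonal on which one of the two entries vanishes.\smallskip

Since Green's paper \cite{green}, most work has been directed at locating these zeroes. Green proved that $b_{p,2}=0$ for $d\geq 2g+1+p$, and Green and Lazarsfeld \cite{GL} proposed the Secant Conjecture for the second row and the Gonality Conjecture for the first. Farkas and Kemeny \cite{FK-secant} proved the Secant Conjecture for general $(C,L)$. Ein and Lazarsfeld \cite{EL} proved the Gonality Conjecture, and effective versions are due to Rathmann \cite{rathmann}, Farkas--Kemeny \cite{FK-gonality} and Niu--Park \cite{NP}. However, even for general $(C,L)$, the two rows can overlap as soon as $d=2g+2$, and the overlap grows to about $g/2$ diagonals. Vanishing theorems say nothing about the entries there.

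\begin{problem}\label{problem}
Determine the Betti table of a general pair $(C,L)$ of genus $g$ and degree $d\geq 2g$.
\end{problem}

Ein and Lazarsfeld showed that, for fixed $k$, the number $b_{r-k,1}$ is a polynomial in $d$ for $d\gg0$. The closest earlier work is that of Lee, Li and Park \cite{LLP}, who use symmetric products and Brill--Noether theory to compute the Betti numbers of general curves of large degree. We claim no novelty for the numbers in large degree. The difficulty in Problem \ref{problem} lies in the range $2g\leq d<3g-3$. There $L\otimes\omega_C^{-1}$ is always special, so vanishing theorems such as Rathmann's do not apply.\smallskip

Our main result solves Problem \ref{problem} in all degrees.

\begin{thm}\label{main}
Let $C$ be a general curve of genus $g\geq2$ and $L$ a general line bundle of degree $d\geq 2g$. For $1\leq p\leq r$ set $k=r-p$, and for $i\geq0$ set
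$$c_{k,i}:=(2k-g-i)\binom{g}{k-i}-\binom{g}{k-i-1}.$$
Then
$$b_{p,1}=\sum_{i<2k-g}c_{k,i}\binom{d-2g}{i},\qquad b_{p-1,2}=-\sum_{i\geq 2k-g}c_{k,i}\binom{d-2g}{i}.$$
\end{thm}

The generality assumptions are explicit dimension conditions, see Theorem \ref{main-explicit}. For example, when $g=6$ and $d=14$ the table is
$$\begin{array}{cccccccc}
1&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot&\cdot\\
\cdot&22&70&84&20&\cdot&\cdot&\cdot\\
\cdot&\cdot&\cdot&6&70&78&35&6
\end{array}$$
The polynomial formula for $b_{p,1}$ fails in degree $2g-1$, see Remark \ref{sharp}.\smallskip

The reason behind Theorem \ref{main} is that the first row is accounted for by pencils. The \emph{rank} of $\alpha\in\KK_{p,1}(C,L)$ is the least dimension of a subspace $W\subseteq \HH^0(L)$ such that $\alpha$ has a representative in $\wedge^pW\otimes\HH^0(L)$. A nonzero syzygy has rank at least $p+1$. Kemeny \cite{kemeny} proved that syzygies of this rank span the linear strand of a general canonical curve. For nonspecial curves we have:

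\begin{thm}\label{span}
The space $\KK_{p,1}(C,L)$ is spanned by syzygies of rank $p+1$ in each of the following cases.
\begin{enumerate}
\item The pair $(C,L)$ is general, $d\geq 2g$, and $p$ is arbitrary.
\item The pair $(C,L)$ is arbitrary and $d\geq 2g+1+p$.
\end{enumerate}
\end{thm}

For $p=1$, the second case is Saint-Donat's theorem on quadrics of rank at most four \cite{SD}. Extremal syzygies of general curves of given gonality in high degree were treated in \cite{projecting}.\smallskip

The method has two further consequences for arbitrary curves. On a curve of gonality $\gamma$, the Gonality Conjecture holds for every $L$ of degree at least $2g+\gamma$, by \cite{NP}. For general $L$ a much smaller degree suffices. Note that $g+2\gamma-3\leq 2g$.

\begin{thm}\label{gonality}
Let $C$ be any smooth curve of genus $g\geq2$ and gonality $\gamma$. Let $L$ be a general line bundle of degree $d\geq g+2\gamma-3$. Then $\KK_{p,1}(C,L)\neq0$ if and only if $1\leq p\leq d-g-\gamma$.
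\end{thm}

Next, let $M_L$ be the kernel of $\HH^0(L)\otimes\OO_C\to L$. The cohomology of general twists of $\wedge^kM_L$ governs the resolution of a large general set of points on $C\subseteq\PP^r$, \cite{FMP}. The Minimal Resolution Conjecture predicts that $h^0\cdot h^1=0$ for such twists. Farkas and Larson \cite{FL} proved this for general curves with $d\geq 2r$, which for nonspecial $L$ means $d\leq 2g$. The case of general $L$ of degree $2g$ goes back to Beauville \cite{beauville}. The prediction is false for $d\geq 2g+2$, see \cite{FMP} and \cite{schneider}. We find the true values.

\begin{thm}\label{twisted}
Let $C$ be any smooth curve of genus $g\geq2$ and $L$ any line bundle of degree $d\geq 2g$. If $B$ is a general line bundle with $\chi(B)=\chi$, then for all $k\geq0$
\begin{align*}
h^0(\wedge^kM_L\otimes B)&=\sum_{i\geq0}\binom{d-2g}{i}\binom{g}{k-i}\max(\chi-2k+i,\,0),\\
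h^1(\wedge^kM_L\otimes B)&=\sum_{i\geq0}\binom{d-2g}{i}\binom{g}{k-i}\max(2k-\chi-i,\,0).
\end{align*}
\end{thm}

The resulting Betti table of the points is given in Corollary \ref{points}.\smallskip

Let us describe the proofs. As in \cite{kemeny}, we test syzygies against the family of all pencils. That paper uses Aprodu's projection maps \cite{aprodu} to spread information from an extremal case to all the others. In \cite{kemeny} one projects from nodes, one at a time. Here we project from the $k$ points of a divisor at once. This turns an element of $\KK_{r-k,1}(C,L)^\vee$ into a section of a sheaf on the Brill--Noether locus $C^1_k$ in the symmetric product. An explicit formula, Proposition \ref{formula}, identifies the values of this section with the pairings against syzygies of minimal rank. The extremal cases are the degrees $2g\leq d<g+2k$, in which the two rows do not yet overlap on the diagonal in question. There are exactly enough of these to determine the Betti numbers in all higher degrees by interpolation.\smallskip

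The main work is to show that the projection map is an isomorphism. The obstruction is the cohomology of a Buchsbaum--Rim complex on $C_k$. We identify the Serre dual of this complex with a combination of two direct images of line bundles on products $C_k\times C_c$. Pushing these line bundles forward to the \emph{other} factor gives complexes which are supported on secant loci and are placed in too high a degree to contribute. Symmetric products were brought into the subject by Voisin \cite{voisin}, and Buchsbaum--Rim complexes on them were used by Agostini \cite{agostini}. Comparing the two projections of a product of symmetric products is also a known device, see for instance \cite{CKP} and \cite{NP}.

\section{Syzygies and Symmetric Products}

\subsection{Preliminaries}
We work over $\C$. A bound $\dim Z\leq n$ with $n<0$ means that $Z$ is empty. Binomial coefficients with negative lower entry are zero. We write $\PP(\mathcal G):=\operatorname{Proj}\Sym\mathcal G$, and use $\HH^j$ also for hypercohomology.\smallskip

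By a \emph{two-term complex} we mean a complex $F=[\cA\to\cB]$ of vector bundles in degrees $0$ and $1$. We set $\rk F=\rk\cA-\rk\cB$ and $\det F=\det\cA\otimes\det\cB^{-1}$. The exterior power $\wedge^nF$ is the sign-isotypic summand of $F^{\otimes n}$. It is the complex
$$\wedge^n\cA\to\wedge^{n-1}\cA\otimes\cB\to\dots\to\Sym^n\cB$$
in degrees $0,\dots,n$. Its class in the derived category depends only on that of $F$. We put $\wedge^nF=0$ for $n<0$.\smallskip

The next lemma is a form of the Eagon--Northcott family of complexes, cf.\ \cite[\S A2.6]{eisenbud}.

\begin{lem}\label{EN}
Let $F$ be a two-term complex of rank $\rho$ on a smooth variety $T$. Let $\pi:Z=\PP(\cH^1(F))\to T$, and assume $\dim Z\leq\dim T-\rho-1$. For each $n\geq0$ there is an exact triangle
$$(\wedge^{\rho-n}F)^\vee\otimes\det F\longrightarrow\wedge^nF\longrightarrow R\pi_*\OO_Z(n)[-n].$$
In particular, $\cH^0(F)\simeq(\wedge^{\rho-1}F)^\vee\otimes\det F$.
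\end{lem}
\begin{proof}
We may assume $\beta:=\rk\cB\geq1$. The scheme $Z$ is the zero locus in $\PP(\cB)$ of the map $\pi^*\cA\to\OO(1)$. By hypothesis it is empty or of codimension $\rk\cA$. Hence $\OO_Z(n)[-n]$ is represented by the Koszul complex which has $\pi^*\wedge^i\cA\otimes\OO(n-i)$ in degree $n-i$.

The terms with $i\leq n$ form a subcomplex, whose direct image is $\wedge^nF$. The terms with $n<i<n+\beta$ have no direct images. The term with $i=n+\beta+l$, $l\geq0$, only has $R^{\beta-1}\pi_*$. It contributes
$$\wedge^{n+\beta+l}\cA\otimes\Sym^l\cB^\vee\otimes\det\cB^{-1}\simeq(\wedge^{\rho-n-l}\cA\otimes\Sym^l\cB)^\vee\otimes\det F$$
in degree $-l-1$. By relative duality and the self-duality of the Koszul complex, the differentials between these terms are dual to those of $\wedge^{\rho-n}F$. So the quotient complex has direct image $(\wedge^{\rho-n}F)^\vee\otimes\det F[1]$, which gives the triangle.

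For $n=1$, the first term of the triangle lies in degrees $\leq0$ and the third in degrees $\geq1$. The last statement follows.
\end{proof}

\begin{lem}\label{interpolation}
Let $P,Q$ be polynomials with $P(t)-Q(t)=\sum_{i\geq0}a_i\binom ti$, and let $n$ be an integer. Suppose $\deg Q<n$, and $P(t)=0$ for all integers $0\leq t<n$. Then
$$P(t)=\sum_{i\geq n}a_i\binom ti,\qquad Q(t)=-\sum_{i<n}a_i\binom ti.$$
\end{lem}
\begin{proof}
If $n\leq0$ then $Q=0$. Otherwise $Q+\sum_{i<n}a_i\binom ti$ has degree less than $n$ and vanishes at $0,\dots,n-1$.
\end{proof}

\subsection{Symmetric Products}
Let $C_n$ be the $n$-th symmetric product of $C$. Let $\cD\subseteq C_a\times C_b$ denote the reduced divisor of pairs of divisors having a common point. For $a=1$ this is the universal divisor.

For a line bundle $A$ on $C$, let $A^{[n]}$ be the bundle on $C_n$ with fibres $\HH^0(A|_D)$, and set $N_A:=\det A^{[n]}$. We use the following standard facts.
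\begin{itemize}
\item $N_A$ is the sign-isotypic part of the direct image of $A^{\boxtimes n}$ under $C^n\to C_n$.
\item $N_{\omega_C}$ is the canonical bundle of $C_n$, and $N_A\otimes N_{A'}^{-1}\otimes N_{A''}\simeq N_{A\otimes A'^{-1}\otimes A''}$.
\item $N_{A(x)}\simeq N_A(x+C_{n-1})$, and the numerical class of $N_A$ depends only on $\deg A$. Hence, for a coherent sheaf $\mathcal G$, the number $\chi(\mathcal G\otimes N_A)$ is a polynomial in $\deg A$ of degree at most $\dim\operatorname{Supp}\mathcal G$.
\end{itemize}

Let $F_A$ be a two-term complex on $C_n$ representing the derived direct image of $(A\boxtimes\OO)(-\cD)$ from $C\times C_n$. Its fibre at $D$ computes the cohomology of $A(-D)$, and there is an exact triangle
\begin{equation}\label{ev}
F_A\to R\Gamma(C,A)\otimes\OO\to A^{[n]}.
\end{equation}
Thus $\rk F_A=\chi(A)-n$ and $\det F_A\simeq N_A^{-1}$.

\begin{lem}\label{swap}
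For line bundles $A,B$ on $C$ and integers $a,b\geq0$ we have
$$\HH^j(C_a,N_A\otimes\wedge^bF_B)\simeq\HH^j\big(C_a\times C_b,(N_A\boxtimes N_B)(-\cD)\big)\simeq\HH^j(C_b,N_B\otimes\wedge^aF_A).$$
\end{lem}
\begin{proof}
The pull-back of $\cD$ to $C_a\times C^b$ is the sum of the $b$ pull-backs of the universal divisor. By the K\"unneth formula over $C_a$, the derived direct image of $(\OO\boxtimes B^{\boxtimes b})(-\cD)$ is $F_B^{\otimes b}$, compatibly with permutations of the factors. Taking sign-isotypic parts shows that $(\OO\boxtimes N_B)(-\cD)$ has derived direct image $\wedge^bF_B$ on $C_a$. This gives the first isomorphism, and the second follows by symmetry.
\end{proof}

\subsection{Background on Syzygies}\label{background}
Let $L$ be a globally generated, nonspecial line bundle of degree $d$. Set $V=\HH^0(L)$, $r=d-g$, $M=M_L$ and $\omega=\omega_C$. On $C_1=C$ we have $F_L\simeq M$, so Lemma \ref{swap} gives
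\begin{equation}\label{M-sym}
\HH^j(C,\wedge^kM\otimes B)\simeq\HH^j(C_k,F_B\otimes N_L).
\end{equation}
If $d=2g+t$ with $t\geq0$, then $M$ has the rank and degree of a sum of $g$ line bundles of degree $-2$ and $t$ line bundles of degree $-1$. Hence
\begin{equation}\label{chi-M}
\chi(\wedge^kM\otimes B)=\sum_{i\geq0}\binom ti\binom g{k-i}(\chi(B)-2k+i).
\end{equation}

Let $p+k=r$ with $p,k\geq1$. Recall from \cite[Ch.\ 2]{AN} that
$$\KK_{p,1}(C,L)\simeq\HH^0(\wedge^pM\otimes L)/\wedge^{p+1}V,\qquad\KK_{p-1,2}(C,L)\simeq\HH^1(\wedge^pM\otimes L).$$
Fixing a generator of $\det V$, we identify $\wedge^pM\otimes L$ with $\wedge^kM^\vee$ and $\wedge^{p+1}V$ with $\wedge^kV^\vee$. Serre duality then gives $\KK_{p-1,2}(C,L)^\vee\simeq\HH^0(\wedge^kM\otimes\omega)$ and
$$\KK_{p,1}(C,L)^\vee\simeq\operatorname{Ker}\big(\HH^1(\wedge^kM\otimes\omega)\to\wedge^kV\otimes\HH^1(\omega)\big).$$
From the sequence
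\begin{equation}\label{koszul}
0\to\wedge^kM\otimes\omega\to\wedge^kV\otimes\omega\to\wedge^{k-1}M\otimes L\otimes\omega\to0
\end{equation}
we see that $\KK_{p-1,2}(C,L)^\vee$ is the kernel, and $\KK_{p,1}(C,L)^\vee$ the cokernel, of the Koszul differential
$$\delta:\wedge^kV\otimes\HH^0(\omega)\to\HH^0(\wedge^{k-1}M\otimes L\otimes\omega).$$

On $C_k$, define sheaves $\cK$ and $\cQ$ by the exact sequence
\begin{equation}\label{KQ}
0\to\cK\to\HH^0(\omega)\otimes\OO\xrightarrow{\ \phi\ }\omega^{[k]}\to\cQ\to0,
\end{equation}
where $\phi$ is evaluation. Taking residues identifies the fibre of $\cQ$ at $D$ with the dual of $\HH^0(\OO_C(D))/\C$. So $\cQ$ is supported on $C^1_k=\{D\mid h^0(D)\geq2\}$.

The pull-back of $N_L$ under $C\times C_{k-1}\to C_k$ is $(L\boxtimes N_L)(-\cD)$. By Lemma \ref{swap}, for all $k\geq1$,
\begin{equation}\label{voisin}
R\Gamma(N_L)\simeq\wedge^kV,\qquad\HH^j(\omega^{[k]}\otimes N_L)\simeq\HH^j(\wedge^{k-1}M\otimes L\otimes\omega).
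\end{equation}
Under these identifications, $\delta$ is the map induced by $\phi\otimes N_L$ on global sections, \cite{voisin}, \cite[\S 1]{EL}. In particular,
\begin{equation}\label{second-row}
\KK_{p-1,2}(C,L)^\vee\simeq\HH^0(C_k,\cK\otimes N_L).
\end{equation}

\section{Brill--Noether Loci and Secant Loci}

For a line bundle $A$ of degree $a$ and an integer $c\geq0$, set
$$Z_c(A):=\{(D,E)\in C_c\times C_{c+a}\mid\OO_C(E-D)\simeq A\}.$$
This set is empty if $c+a<0$. If $A=L\otimes\omega^{-1}$ with $L$ nonspecial, then the divisors $E$ which occur fail to impose independent conditions on $|L|$.

\begin{defin}
A line bundle $A$ of degree $a$ is \textbf{secant-general} if $\dim Z_c(A)\leq 2c+a-g$ for all $c\geq0$.
\end{defin}

\begin{lem}\label{general}
A general line bundle of any given degree is secant-general.
\end{lem}
\begin{proof}
If $c+a>2g-2$ then $Z_c(A)$ is a $\PP^{c+a-g}$-bundle over $C_c$. For the finitely many other values of $c$, use that $Z_c(A)$ is a fibre of the difference map $C_c\times C_{c+a}\to\operatorname{Pic}^a(C)$.
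\end{proof}

The following vanishing result is the basis for all our theorems.

\begin{prop}\label{product}
Let $A$ be secant-general of degree $a$, set $A'=\omega\otimes A^{-1}$, and let $B$ be any line bundle. For $k,c\geq0$ put $m=g-1-a-c-k$ and
$$T^j_c:=\HH^j(C_k,N_{A'}\otimes\wedge^cF_B).$$
\begin{enumerate}
\item If $m<0$, then $T^j_c=0$ for $j<k$. If moreover $2c+a<g$, then $T^j_c=0$ for all $j$.
\item If $m\geq0$, $2m+a<g$ and $B=\omega$, then $T^j_c=0$ for $j<\min(k,c-m)$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma \ref{swap}, $T^j_c\simeq\HH^j(C_c,N_B\otimes\wedge^kF_{A'})$. On $C_c$ the complex $F_{A'}$ has rank $\rho=g-1-a-c=m+k$. The fibre of $\cH^1(F_{A'})$ at $D$ is dual to $\HH^0(A(D))$. So the points of $Z:=\PP(\cH^1(F_{A'}))$ are those of $Z_c(A)$, and
$$\dim Z\leq2c+a-g=c-\rho-1.$$
Lemma \ref{EN} therefore gives an exact triangle
$$N_B\otimes N_{A'}^{-1}\otimes(\wedge^mF_{A'})^\vee\to N_B\otimes\wedge^kF_{A'}\to N_B\otimes R\pi_*\OO_Z(k)[-k].$$
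The third term has no cohomology in degrees less than $k$, and it is zero if $2c+a<g$. The first term is zero if $m<0$. This proves (1).

In case (2), Serre duality on $C_c$ and Lemma \ref{swap} show that $\HH^j$ of the first term is dual to
$$\HH^{c-j}(C_c,N_{A'}\otimes\wedge^mF_{A'})\simeq\HH^{c-j}(C_m,N_{A'}\otimes\wedge^cF_{A'}).$$
As $2m+a<g$, the set $Z_m(A)$ is empty. So on $C_m$ the complex $F_{A'}$ is a vector bundle in degree zero. The last group thus vanishes for $c-j>m$.
\end{proof}

We apply this to the sheaf $\cK$ from (\ref{KQ}). Let $G^1_k(C)$ be the variety of pencils of degree $k$, and consider the condition
\begin{equation}\label{BN}
\dim G^1_k(C)\leq2k-g-2.
\end{equation}
It holds on any curve when $k$ is less than the gonality. On a general curve it holds for all $k$, by the Brill--Noether Theorem \cite[Ch.\ V]{ACGH}.

\begin{prop}\label{vanishing}
Let $1\leq k\leq g-1$ and assume (\ref{BN}). Let $L$ be a line bundle of degree $d\geq\min(2g,g+2k-1)$ such that $L\otimes\omega^{-1}$ is secant-general. Then
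$$\HH^i(C_k,\cK\otimes N_L)=0\quad\text{for all }i>0.$$
If $2g\leq d<g+2k$, then also $\HH^0(C_k,\cK\otimes N_L)=0$.
\end{prop}
\begin{proof}
Let $G=[\HH^0(\omega)\otimes\OO\to\omega^{[k]}]$, a two-term complex of rank $g-k$. Set
$$b=g-k-1,\qquad A=L\otimes\omega^{-1},\qquad a=d-2g+2,\qquad A'=\omega\otimes A^{-1}.$$
A point of $\PP(\cQ)$ is a pencil of degree $k$ together with one of its members. By (\ref{BN}), $\dim\PP(\cQ)\leq2k-g-1=k-\rk G-1$. Lemma \ref{EN} gives $\cK\simeq(\wedge^bG)^\vee\otimes N_\omega^{-1}$. Hence, by Serre duality,
\begin{equation}\label{dual}
\HH^i(C_k,\cK\otimes N_L)^\vee\simeq\HH^{k-i}(C_k,N_{A'}\otimes\wedge^bG).
\end{equation}

We now compare $G$ with $F_\omega=[\cA\to\cB]$. The surjection $\cH^1(F_\omega)\to\HH^1(\omega)\otimes\OO=\OO$ gives a surjection $\lambda:\cB\to\OO$ which kills the image of $\cA$. By (\ref{ev}), the subcomplex $[\cA\to\operatorname{Ker}\lambda]$ is isomorphic to $G$ in the derived category. Contraction with $\lambda$ is a surjection $\Sym^l\cB\to\Sym^{l-1}\cB$ with kernel $\Sym^l(\operatorname{Ker}\lambda)$, and it commutes with the differentials. We obtain an exact triangle
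$$\wedge^bG\to\wedge^bF_\omega\to\wedge^{b-1}F_\omega[-1].$$
In the notation of Proposition \ref{product} with $B=\omega$, and with $T^j_{-1}=0$, this gives exact sequences
\begin{equation}\label{sandwich}
T^{j-2}_{b-1}\to\HH^j(C_k,N_{A'}\otimes\wedge^bG)\to T^j_b.
\end{equation}

The integer $m$ of Proposition \ref{product} equals $-a$ for $c=b$, and $1-a$ for $c=b-1$. Suppose $d\geq2g$. Then $a\geq2$ and both values of $m$ are negative. So the outer terms of (\ref{sandwich}) vanish for $j<k$, and (\ref{dual}) gives the first claim. If also $d<g+2k$, then $2b+a=d-2k<g$. The outer terms then vanish for all $j$, which gives the second claim.

It remains to treat $g+2k-1\leq d<2g$. If $m<0$ we argue as before. If $m\geq0$, then $2m+a\leq2-a=2g-d<g$, so part (2) of Proposition \ref{product} applies. For $c=b$ we have $c-m=d-g+1-k\geq k$. For $c=b-1$ we have $c-m\geq k-2$. So again the outer terms of (\ref{sandwich}) vanish for $j<k$.
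\end{proof}

\section{Projection from a Divisor}

We keep the notation of \S\ref{background}, so that $p+k=r$ with $p,k\geq1$. Composing (\ref{voisin}) with $\omega^{[k]}\to\cQ$, we obtain the \emph{projection map}
$$pr:\KK_{p,1}(C,L)^\vee=\operatorname{Coker}(\delta)\longrightarrow\HH^0(C_k,\cQ\otimes N_L).$$

We first make this map explicit. For $x\in C$, trivialize the fibre of $L$ at $x$ and let $e_x\in V^\vee$ be evaluation. Contraction with $e_x$ is Aprodu's projection from $x$. For a reduced divisor $D=x_1+\dots+x_k$ set $e_D=e_{x_1}\wedge\dots\wedge e_{x_k}$.

Let $\eta\in\HH^0(\wedge^{k-1}M\otimes L\otimes\omega)$. Near each $x_i$ choose a lift $\tilde\eta$ of $\eta$ to $\wedge^kV\otimes\omega$ in (\ref{koszul}). Under (\ref{voisin}), the value of $\eta$ at $D$ is the element of $\HH^0(\omega|_D)$ with components
\begin{equation}\label{value}
e_D(\tilde\eta(x_i))=\pm\,e_{D-x_i}(\eta(x_i)),\qquad1\leq i\leq k.
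\end{equation}
That is, we project $\eta$ from all points of $D$ but one, and evaluate at the remaining point.

The image of $e_D$ in $\HH^0(\wedge^kM^\vee)$ vanishes along $D$, because $e_{x_i}$ is zero on the fibre of $M$ at $x_i$. So for $f\in\HH^0(\OO_C(D))$ the product $fe_D$ is a regular section of $\wedge^kM^\vee\simeq\wedge^pM\otimes L$. Let $\alpha_{D,f}\in\KK_{p,1}(C,L)$ be its class. These are the syzygies of the Green--Lazarsfeld construction \cite[Appendix]{green}.

\begin{prop}\label{formula}
The syzygy $\alpha_{D,f}$ is zero or has rank $p+1$. For $\eta\in\KK_{p,1}(C,L)^\vee$ we have
$$\langle\eta,\alpha_{D,f}\rangle=\pm\langle pr(\eta)(D),f\rangle,$$
where the pairing on the right is the sum of the residues along $D$.
\end{prop}
\begin{proof}
Suppose $e_D\neq0$. Then $W=\HH^0(L(-D))$ has dimension $p+1$, and $e_D$ corresponds to $w_0\wedge\dots\wedge w_p$ for a basis $w_0,\dots,w_p$ of $W$. So $\alpha_{D,f}$ is represented by
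$$\sum_i(-1)^iw_0\wedge\dots\wedge\widehat{w_i}\wedge\dots\wedge w_p\otimes fw_i\in\wedge^pW\otimes V.$$

The map $fe_D:\wedge^kV\otimes\omega\to\omega(D)$ defines a morphism from (\ref{koszul}) to the sequence
$$0\to\omega\to\omega(D)\to\omega(D)|_D\to0.$$
By definition, $\langle\eta,\alpha_{D,f}\rangle$ is the image in $\HH^1(\omega)$ of the coboundary of $\eta$. By naturality it is the coboundary of the polar part of $f\cdot e_D(\tilde\eta)$, which is $\pm\sum_i\operatorname{Res}_{x_i}f\cdot e_D(\tilde\eta)$. Now use (\ref{value}).
\end{proof}

\begin{thm}\label{iso}
The map $pr$ is an isomorphism if $k\geq g$, or if the hypotheses of Proposition \ref{vanishing} hold.
\end{thm}
\begin{proof}
The bundle $N_L$ has no higher cohomology. Splitting (\ref{KQ}) into two short exact sequences therefore gives an exact sequence
$$0\to\HH^1(\cK\otimes N_L)\to\KK_{p,1}(C,L)^\vee\xrightarrow{\ pr\ }\HH^0(\cQ\otimes N_L)\to\HH^2(\cK\otimes N_L).$$
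If $k\geq g$, a general divisor of degree $k$ is nonspecial, so $\cK=0$. Otherwise apply Proposition \ref{vanishing}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gonality}]
Since $d\geq g+1$, the general bundle $L$ is nonspecial and globally generated. The nonvanishing for $1\leq p\leq r-\gamma$ is the Green--Lazarsfeld Nonvanishing Theorem \cite[Appendix]{green}, applied to a pencil of degree $\gamma$. The vanishing for $p=0$ and for $p\geq r$ is clear.

In the remaining cases $1\leq k\leq\gamma-1\leq g-1$. Then $G^1_k(C)=\emptyset$, so $\cQ=0$, and also $d\geq g+2k-1$. By Lemma \ref{general} and Theorem \ref{iso}, $\KK_{p,1}(C,L)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{span}]
We may assume $p,k\geq1$. In case (2) we have $k\geq g+1$. So in both cases $pr$ is injective by Theorem \ref{iso}. Suppose $\eta\in\KK_{p,1}(C,L)^\vee$ annihilates all the $\alpha_{D,f}$. By Proposition \ref{formula}, the section $pr(\eta)$ is zero in the fibre of $\cQ\otimes N_L$ at each reduced divisor. We must deduce that $pr(\eta)=0$.\smallskip

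Suppose $k\geq g+1$, with $C$ arbitrary. Then $\cK=0$, so $\cQ$ has projective dimension at most one, and its associated points have codimension at most one. Further, $\cQ$ is locally free away from the locus of special divisors, which has dimension at most $g-1\leq k-2$. Hence $\cQ$ is torsion free and $pr(\eta)=0$.\smallskip

Suppose $k\leq g$ and $C$ is general. For $k<g$, the sheaf $\cK$ has a locally free resolution of length $g-k-1$, by the proof of Proposition \ref{vanishing}. For $k=g$ it is zero. So $\cQ$ has projective dimension at most $g-k+1$. Its support $C^1_k$ is empty or of pure codimension $g-k+1$. Thus the associated points of $\cQ$ are the generic points of $C^1_k$.

Let $D$ be a general point of a component of $C^1_k$. Then $h^0(D)=2$, and the determinantal scheme $C^1_k$ is smooth at $D$, by \cite[Ch.\ IV, \S1]{ACGH} and the Gieseker--Petri Theorem. Near $D$ the sheaf $\cQ$ is cyclic, and so it is a line bundle on this smooth scheme. The pencil $|D|$ is base-point free, since $\dim(C+C^1_{k-1})\leq2k-g-2$. Such a pencil has only finitely many nonreduced members, so $D$ is reduced. Hence $pr(\eta)$ vanishes at every associated point of $\cQ$, and $pr(\eta)=0$.
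\end{proof}

\section{The Betti Numbers}

We start with general twists, for which the argument is slightly simpler.

\begin{proof}[Proof of Theorem \ref{twisted}]
The case $k=0$ is clear, so let $k\geq1$. By (\ref{chi-M}) it suffices to prove the formula for $h^0$. Let $\cK_B=\cH^0(F_B)$ and $\cQ_B=\cH^1(F_B)$ on $C_k$. By (\ref{M-sym}),
$$\HH^0(\wedge^kM_L\otimes B)\simeq\HH^0(C_k,\cK_B\otimes N_L).$$
If $\chi\leq k$, then $\HH^0(B(-D))=0$ for general $D\in C_k$. So $\cK_B=0$, and both sides of the formula are zero.\smallskip

Assume $c:=\chi-k-1\geq0$. By Lemma \ref{general}, both $\omega\otimes B^{-1}$ and $A:=L\otimes B^{-1}$ are secant-general. The points of $\PP(\cQ_B)$ are those of $Z_k(\omega\otimes B^{-1})$, so
\begin{equation}\label{dimQB}
\dim\PP(\cQ_B)\leq2k-\chi-1=k-\rk F_B-1.
\end{equation}
By Lemma \ref{EN}, $\cK_B\simeq(\wedge^cF_B)^\vee\otimes N_B^{-1}$. Thus $\HH^i(\cK_B\otimes N_L)$ is dual to the group $T^{k-i}_c$ of Proposition \ref{product}. Write $d=2g+t$. In the notation of that proposition,
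$$a=g+1+t-\chi,\qquad m=-1-t,\qquad2c+a-g=\chi-2k-1+t.$$
Hence $\cK_B\otimes N_L$ has no higher cohomology, and it has no cohomology at all if $t\leq2k-\chi$.\smallskip

Now keep $B$ fixed. The numbers $P(t)=\chi(\cK_B\otimes N_L)$ and $Q(t)=\chi(\cQ_B\otimes N_L)$ are polynomials in $t=\deg L-2g$. By (\ref{M-sym}), their difference $P-Q$ is given by (\ref{chi-M}). By (\ref{dimQB}), $\deg Q<2k-\chi$. The previous paragraph applies to a general line bundle of each degree at least $2g$, and shows that $P(t)=0$ for $0\leq t<2k-\chi$. Lemma \ref{interpolation} now computes $P$. Since $h^0(\cK_B\otimes N_L)=P(d-2g)$, the theorem follows.
\end{proof}

\begin{cor}\label{points}
Let $C\subseteq\PP^r$ be any smooth, linearly normal curve of genus $g\geq2$ and degree $d\geq2g+1$. Let $u\geq4$ and $1\leq\chi\leq d$, and let $\Gamma\subseteq C$ be a general set of $ud+1-g-\chi$ points. The Betti table of $\Gamma$ consists of the Betti table of $C$ and two further rows. Their entries $b_{k+1,u-1}(\Gamma)$ and $b_{k,u}(\Gamma)$ are, respectively, the numbers $h^0$ and $h^1$ of Theorem \ref{twisted}.
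\end{cor}
\begin{proof}
We recall the standard reduction, cf.\ \cite{FMP}. The curve is projectively normal, and the ideal of $\Gamma$ in its coordinate ring is $J=\bigoplus_q\HH^0(L^q(-\Gamma))$. The bundle $B=L^u(-\Gamma)$ is general with $\chi(B)=\chi$. So $\HH^0(B\otimes L^{-1})=0$ and $\HH^1(B)=0$. The only Koszul groups of $J$ are therefore
$$\KK_{k,u}(J)=\HH^0(\wedge^kM_L\otimes B),\qquad\KK_{k-1,u+1}(J)=\HH^1(\wedge^kM_L\otimes B).$$
The table of $C$ lies in the rows $q\leq2$ and $u\geq4$, so the long exact sequence of Koszul cohomology gives the claim.
\end{proof}

We finish with Theorem \ref{main}. By the Brill--Noether Theorem and Lemma \ref{general}, it is a special case of the following statement.

\begin{thm}\label{main-explicit}
Let $C$ be a smooth curve of genus $g\geq2$ which satisfies (\ref{BN}) for $1\leq k\leq g-1$. Let $L$ be a line bundle of degree $d\geq2g$ such that $L\otimes\omega_C^{-1}$ is secant-general. Then the formulae of Theorem \ref{main} hold for $(C,L)$.
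\end{thm}
\begin{proof}
For $k=0$ the formulae read $b_{r,1}=0$ and $b_{r-1,2}=g$. These hold since $\wedge^rM\otimes L\simeq\OO_C$.

Fix $k\geq1$, and consider the polynomials
$$P(t)=\chi(\cK\otimes N_L),\qquad Q(t)=\chi(\cQ\otimes N_L)$$
in the variable $t=\deg L-2g$. By (\ref{KQ}), (\ref{voisin}) and (\ref{koszul}),
\begin{align*}
P(t)-Q(t)&=g\binom{r+1}k-\chi(\wedge^{k-1}M\otimes L\otimes\omega)\\
&=\binom{g+1+t}k+\chi(\wedge^kM\otimes\omega).
\end{align*}
We expand the second term by (\ref{chi-M}), and the first as
$$\binom{g+1+t}{k}=\sum_{i\geq0}\binom ti\left(\binom g{k-i}+\binom g{k-i-1}\right).$$
The result is
\begin{equation}\label{difference}
P(t)-Q(t)=-\sum_{i\geq0}c_{k,i}\binom ti.
\end{equation}

The group $\HH^1(\wedge^{k-1}M\otimes L\otimes\omega)$ is dual to $\HH^0(\wedge^{p+1}M)$, which lies in $\wedge^pV\otimes\HH^0(M)=0$. Comparing the source and target of $\delta$, we find
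$$b_{p-1,2}-b_{p,1}=P(d-2g)-Q(d-2g).$$
The sheaf $\cK\otimes N_L$ has no higher cohomology: for $k\geq g$ it is zero, and for $k<g$ this is Proposition \ref{vanishing}. By (\ref{second-row}) we conclude that
$$b_{p-1,2}=P(d-2g),\qquad b_{p,1}=Q(d-2g).$$

It remains to separate $P$ from $Q$ in (\ref{difference}). If $k\geq g$, then $P=0$ and $c_{k,i}=0$ for all $i\geq2k-g$, so we are done. Let $k<g$. By (\ref{BN}), the support of $\cQ$ has dimension at most $2k-g-1$, so $\deg Q<2k-g$. For $0\leq t<2k-g$, Proposition \ref{vanishing} applied to a general line bundle of degree $2g+t$ gives $P(t)=0$. Lemma \ref{interpolation} with $n=2k-g$ completes the proof.
\end{proof}

\begin{remark}\label{sharp}
The bound $d\geq2g$ cannot be lowered. For $g=6$ and $k=4$ the theorem gives $b_{r-4,1}=5(d-10)$, the contribution of the five pencils of degree four. For $d=11$ this would predict five quadrics. But a general curve of genus $6$ and degree $11$ in $\PP^5$ is projectively normal by \cite{GL}, and so lies on exactly four independent quadrics. Our method does not determine the table in degree $2g-2$, the setting of the Prym--Green Conjecture.
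\end{remark}

\end{document}
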